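\documentclass[12pt,leqno]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\title[Lipschitz homotopy groups]{On nontriviality of the Lipschitz homotopy groups of the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\eps{\varepsilon}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\T{{\mathcal T}}
\def\F{{\mathcal F}}
\def\x{{\mathbf x}}
\def\e{{\mathbf e}}
\def\lip{{\rm Lip\,}}
\def\ev{{\rm ev}}
\def\pil{\pi^{\rm Lip}}
\newcommand{\bbbr}{\mathbb R}
\newcommand{\bbbz}{\mathbb Z}
\newcommand{\Heis}{\mathbb H}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\begin{document}

\sloppy

\begin{abstract}
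We prove that the Lipschitz homotopy group $\pil_k(\Heis^n)$ of the Heisenberg group is uncountable
whenever $n\geq 2$ and $k\geq 2n-1$. For a given $n$, at most one of these groups was known to be nontrivial.
This completes the list of nontrivial Lipschitz homotopy groups of $\Heis^2$ and $\Heis^3$.
The fillings that we rule out have arbitrarily large dimension, yet the obstruction
comes from unrectifiability in dimension $n+2$ alone. As an application we show that in the same dimensions
the Riemannian Heisenberg group has no linear bound for Lipschitz extensions of spheres.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

The {\em Lipschitz homotopy group} $\pil_k(X)$ of a metric space $X$ is defined in the same way as $\pi_k(X)$,
except that all mappings and homotopies are required to be Lipschitz. If $X$ is a geodesic space, then this group
is trivial precisely when every Lipschitz mapping $S^k\to X$ has a Lipschitz extension to the ball.

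These groups were introduced by DeJarnette, Haj\l{}asz, Lukyanenko and Tyson \cite{DHLT} in their study of Sobolev mappings
into the Heisenberg group $\Heis^n$ with the Carnot-Carath\'eodory metric. The group $\Heis^n$ is homeomorphic to
$\bbbr^{2n+1}$, but its Lipschitz homotopy groups need not vanish, and the basic problem is to decide which of them do.
To our knowledge the following cases are the only ones that have been decided.
\begin{itemize}
\item $\pil_k(\Heis^n)=0$ for $1\leq k<n$, \cite{gromov,WY1}.
\item $\pil_k(\Heis^1)=0$ for $k\geq 2$, \cite{WY2}.
\item $\pil_n(\Heis^n)\neq 0$, \cite{BF,DHLT,RW}.
\item $\pil_{2n-1}(\Heis^n)\neq 0$ for even $n$, \cite{HST}.
\item $\pil_{n+1}(\Heis^n)\neq 0$ for $n\geq 2$, \cite{hajlasz}.
\end{itemize}
The natural candidates for further nontrivial elements are compositions of an essential mapping $\beta:S^k\to S^n$ with
a horizontal embedding of $S^n$. However, Wenger and Young \cite{WY2} discovered that such a composition has a
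Lipschitz extension to the ball whenever $k\geq n+2$ and $\beta$ is a suspension.
The main result of this paper solves the problem for all $k\geq 2n-1$.

\begin{theorem}
\label{main}
If $n\geq 2$ and $k\geq 2n-1$, then the group $\pil_k(\Heis^n)$ is uncountable.
\end{theorem}

Together with the results listed above it gives the complete answer in two groups.

\begin{corollary}
If $n=2$ or $n=3$, then $\pil_k(\Heis^n)\neq 0$ if and only if $k\geq n$.
\end{corollary}

\begin{remark}
For $n\geq 4$ there remain the $n-3$ values $n+2\leq k\leq 2n-2$. Wenger and Young asked whether the groups are trivial
in that range. We do not answer their question; the invariants used here vanish for these $k$.
\end{remark}

Note that Theorem~\ref{main} also applies when $\pi_k(S^n)=0$, as happens for $n=7$ and $k=19$, \cite{toda}.

We use the unrectifiability of $\Heis^n$, reproved by Haj\l{}asz and Malekzadeh \cite{HM}. They test a Lipschitz image
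in a metric space by projecting it to a Euclidean space. Their proof rests on a count: the image of the part of a
$k$-dimensional cube where the rank equals $j<k$ is essentially covered by $m^j$ balls of radius comparable to $1/m$,
far fewer than the $m^k$ small cubes available in the domain. Both ideas have parallels here.
A filling of $S^k$ may have a large projection, but the projection of the $(n+2)$-skeleton of any triangulation of
the filling has measure zero. This is enough to define cocycles on the whole filling. Cocycles attached to distant parts of
$\Heis^n$ have disjoint supports, so together they define a mapping into a {\em wedge} of Eilenberg-MacLane spaces,
and such a wedge has homotopy in all large dimensions. A similar count appears twice. A surplus of cubes in the domain gives room to construct
Lipschitz spheres that represent these homotopy classes. It also lets us load a sphere with more
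small pieces than the $n$-skeleton of any Lipschitz filling can reach.

Several ideas are borrowed. Detecting a horizontal sphere by linking is the method used for $k=n$, and the fact that
the Hopf mapping survives in $\Heis^n$ is the theorem of \cite{hajlasz}.
The estimate in Lemma~\ref{front} goes back to Gromov \cite[3.1.A]{gromov}.
Lemmas~\ref{iteration} and~\ref{atom} extend to complexes with many cells a construction that Wenger and Young \cite{WY2},
following Kaufman \cite{kaufman}, carried out for a single cell. Whitehead products of infinitely many shrinking spheres
appear already in the work of Barratt and Milnor \cite{BM}.

The paper is organized as follows. In Section~\ref{wedges} we state an extension theorem (Theorem~\ref{extension})
and deduce Theorem~\ref{main} from it. In Section~\ref{heisenberg} we construct the cocycles and reduce
Theorem~\ref{extension} to the existence of certain Lipschitz mappings. These mappings are constructed
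in Section~\ref{selfsimilar}. Section~\ref{ap} contains an application to the Riemannian Heisenberg group.

Throughout the paper $n\geq 2$. The letter $C$ denotes positive constants that may change from line to line,
$\H^s$ is the Hausdorff measure, and $\lip f$ is the Lipschitz constant of $f$. Points of
$\Heis^n=\bbbr^n\times\bbbr^n\times\bbbr$ are written as $(x,y,z)$, and $\x(x,y,z)=x$. The standard basis of $\bbbr^n$ is
$\e_1,\ldots,\e_n$. Polyhedra are compact, and $P^j$ is the $j$-skeleton of a complex $P$.
We use freely that a continuous mapping between polyhedra which is Lipschitz on a subpolyhedron is homotopic,
relative to that subpolyhedron, to a Lipschitz mapping. The suspension $\Sigma A$ of a polyhedron $A$ is
$A\times[0,1]$ with a cone attached to each end. For the standard facts from homotopy theory see \cite{hatcher}.

\section{Mappings into wedges of Eilenberg-MacLane spaces}
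\label{wedges}

\begin{definition}
A {\em model of degree $q$} is a polyhedron $A$ with a class $\kappa\in H^{q-1}(A;\bbbz_2)$, of one of the following kinds.
\begin{enumerate}
\item[(A)] $q=n$, $A=S^{n-1}$, and $\kappa\neq 0$.
\item[(B)] $q=n+1$, $A=S^n$, and $\kappa\neq 0$.
\item[(C)] $n\geq 4$, $q=n+1$, $A$ is $(n-1)$-connected, and $\kappa$ is arbitrary.
\end{enumerate}
\end{definition}

In each case $\Sigma A$ is $(q-1)$-connected. The suspension of $\kappa$ will also be denoted by $\kappa$.

Let $(A_i,\kappa_i)$, $i=1,\ldots,r$, be models of degrees $q_i$. Put
$$
K_i=K(\bbbz_2,q_i),
\qquad
\K=K_1\vee\ldots\vee K_r.
$$
Let $Y$ be the polyhedron obtained by joining a point $y_0$ with $r$ segments to vertices of
$\Sigma A_1,\ldots,\Sigma A_r$. Let $\chi:Y\to\K$ send the segments to the base point and
send $\Sigma A_i$ to $K_i$ by a mapping that represents $\kappa_i$.

The next theorem says that a suitable Lipschitz mapping of $Y$ into $\Heis^n$ is at least as hard to extend as $\chi$.

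\begin{theorem}
\label{extension}
There is a Lipschitz mapping $b:Y\to\Heis^n$ with $b(y_0)=0$, and a compact set $\Omega\subset\bbbr^n$ disjoint from the
line $\bbbr\e_1$, with the following property. Let $Z$ be a polyhedron containing $Y$, let $Z'\subset Z$ be a subpolyhedron,
and let $G:Z\to\Heis^n$ be a Lipschitz extension of $b$ such that $\x(G(Z'))\cap\Omega=\emptyset$.
Then there is a continuous mapping $\Theta:Z\to\K$ such that $\Theta|_Y$ is homotopic to $\chi$ and
$\Theta$ sends $Z'$ to the base point.
\end{theorem}

We will also need a purely topological fact.

\begin{proposition}
\label{topology}
For every $k\geq 2n-1$ there are models and a mapping $h:S^k\to Y$ such that $\chi\circ h$ is not homotopic to a constant.
\end{proposition}

We first show how these two results imply the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Represent the class from Proposition~\ref{topology} by a piecewise linear mapping $h:D\to Y$, where $D=[0,1]^k$ and
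$h(\partial D)=\{y_0\}$. Let $g=b\circ h$, and choose $M$ so that $\x(g(D))\cup\Omega\subset B(0,M)$. The mappings
$$
\rho_j(x,y,z)=\big(2^{-j}(x+4M\e_1),\,2^{-j}y,\,4^{-j}z\big),
\qquad j=1,2,\ldots,
$$
are similarities of $\Heis^n$ with ratio $2^{-j}$, see \eqref{similarity} below. The balls
$2^{-j}B(4M\e_1,M)\subset\bbbr^n$ are pairwise disjoint.

Regard $S^k$ as the boundary of the unit $(k+1)$-cube, and in one of its faces take the cubes $D_j=2^{-j}[1,5/4]^k$.
There is a Lipschitz function $\phi:S^k\to\bbbr$ equal to $4M2^{-j}$ on $D_j$ for each $j$. For a set $S$ of positive
integers define $g_S:S^k\to\Heis^n$ as a rescaled copy of $\rho_j\circ g$ on $D_j$ for $j\in S$, and as $(\phi\e_1,0,0)$ elsewhere.
These mappings are Lipschitz and they agree at a base point outside the cubes.
It suffices to prove that no two of them are Lipschitz homotopic.

Suppose that $H:S^k\times[0,1]\to\Heis^n$ is a Lipschitz homotopy from $g_S$ to $g_{S'}$ and that $j\in S\setminus S'$.
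Let $Z$ be $S^k\times[0,1]$ with the simplicial mapping cylinder of $h$ attached along $D_j\times\{0\}$.
Let $G=\rho_j^{-1}\circ H$ on $S^k\times[0,1]$. On the mapping cylinder let $G$ be the simplicial retraction onto $Y$ followed by $b$.
Let $Z'$ consist of $S^k\times\{1\}$, of the closure of $(S^k\setminus D_j)\times\{0\}$, and of the part of the mapping
cylinder that lies over $\partial D_j$. Every point of $\x(G(Z'))$ is on the line $\bbbr\e_1$ or outside $B(0,M)$.
Hence Theorem~\ref{extension} provides a mapping $\Theta$.

The inclusion of $D_j\times\{0\}$ in $Z$ is homotopic to $h$ by a homotopy that keeps the boundary in $Z'$.
Therefore the restriction of $\Theta$ to $S^k\times\{0\}$ represents the class of $\chi\circ h$. It is also homotopic to
the restriction to $S^k\times\{1\}$, which is constant. This is a contradiction.
\end{proof}

The proof of Proposition~\ref{topology} uses the generalized Whitehead product \cite{arkowitz}. It assigns to
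$f:\Sigma B\to U$ and $f':\Sigma B'\to U$ a mapping $[f,f']:\Sigma(B\wedge B')\to U$, naturally in $B$, $B'$ and $U$.
In the rest of this section suspensions are reduced, $\Omega U$ is the loop space, and $\ev:\Sigma\Omega U\to U$ is the evaluation.
The following result is classical, \cite{ganea}.

\begin{lemma}[Ganea]
\label{ganea}
Let $U$ and $V$ be simply connected CW complexes. The homotopy fiber of $U\vee V\to U\times V$ is
$\Sigma(\Omega U\wedge\Omega V)$, and it is mapped to $U\vee V$ by $[\ev,\ev]$. The fibration splits after looping,
so $\Omega[\ev,\ev]$ has a left homotopy inverse.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{topology}]
Let $B_j=\Omega K_1\wedge\ldots\wedge\Omega K_j$ and $U_j=K_1\vee\ldots\vee K_j$. Define $w_j:\Sigma B_j\to U_j$ by
$w_1=\ev$ and $w_j=[w_{j-1},\ev]$, and let $w_j^\#:B_j\to\Omega U_j$ be the adjoint mapping.

We claim that $\Sigma w_j^\#$ has a left homotopy inverse for $j\geq 1$, and that $\Omega w_j$ has one for $j\geq 2$.
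The mapping $w_1^\#$ is the identity. For $j\geq 2$ we have
$$
w_j=[\ev,\ev]\circ\Sigma(w_{j-1}^\#\wedge{\rm id}).
$$
By the induction hypothesis and Lemma~\ref{ganea}, $\Omega w_j$ has a left inverse $\ell:\Omega U_j\to\Omega\Sigma B_j$.
Then $\ev\circ\Sigma\ell$ is a left inverse of $\Sigma w_j^\#$, and the claim follows. In particular, for $r\geq 2$ the mapping
$w_r$ is injective on homotopy groups.

Regard $\kappa_i$ as a mapping $A_i\to\Omega K_i=K(\bbbz_2,q_i-1)$. Let $w:\Sigma(A_1\wedge\ldots\wedge A_r)\to Y$
be the iterated Whitehead product of the inclusions of the $\Sigma A_i$. By naturality
$\chi\circ w=w_r\circ\Sigma(\kappa_1\wedge\ldots\wedge\kappa_r)$. Thus it suffices to find $r\geq 2$ models for which
\begin{equation}
\label{smash}
\pi_k\big(\Sigma(A_1\wedge\ldots\wedge A_r)\big)\to\pi_k(\Sigma B_r)
\quad
\mbox{is not the zero homomorphism.}
\end{equation}

If $k=r(n-1)+1$, take $r$ models of kind (A). If $k=r(n-1)+2$, replace one of them by the model of kind (B).
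In both cases $\Sigma(A_1\wedge\ldots\wedge A_r)=S^k$, and its mapping to $\Sigma B_r$ is nonzero in homology modulo $2$.
This gives \eqref{smash} for all $k\geq 2n-1$ when $n\leq 3$, and for $k=2n-1$ and $k=2n$ when $n\geq 4$.

Now let $n\geq 4$ and $k\geq 2n+1$. Write $k=rn+1+s$ with $r\geq 2$ and $0\leq s<n$.
The space $L=K(\bbbz_2,n)$ has finite type, so there is a polyhedron $A$ with a $k$-connected mapping $\kappa:A\to L$.
Take $r$ copies of this model of kind (C). Then $B_r=L^{\wedge r}$ and the homomorphism in \eqref{smash} is onto.
It remains to see that $\pi_k(\Sigma L^{\wedge r})\neq 0$.

The space $\Sigma L^{\wedge r}$ is $rn$-connected. By the Freudenthal theorem its $k$th homotopy group is mapped onto the
stable group $\pi^s_{rn+s}(L^{\wedge r})$. By the same theorem, the canonical mapping of spectra
$\Sigma^\infty L\to\Sigma^nH\bbbz_2$ is $2n$-connected. Its smash product with $L^{\wedge(r-1)}$ is $(r+1)n$-connected, so
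$\pi^s_{rn+s}(L^{\wedge r})$ is mapped onto
$$
\tilde H_{(r-1)n+s}\big(L^{\wedge(r-1)};\bbbz_2\big).
$$
This group is nonzero by the K\"unneth formula, because the Steenrod square $Sq^s$ of the fundamental class of $L$ is nonzero
for $0\leq s\leq n$.
\end{proof}

\section{Heisenberg groups}
\label{heisenberg}

We use the coordinates of \cite{WY2}, in which the group law is
$$
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+\langle y,x'\rangle).
$$
A curve is horizontal if $dz=\langle y,dx\rangle$ along it. Its length is the Euclidean length of its projection to the
$(x,y)$-space, and $d_{cc}$ is the associated distance. The dilations are
$\delta_\lambda(x,y,z)=(\lambda x,\lambda y,\lambda^2z)$. Composing a dilation with a left translation we see that
\begin{equation}
\label{similarity}
\tau(x,y,z)=(\lambda x+\xi,\,\lambda y,\,\lambda^2z+\zeta)
\end{equation}
is a similarity with ratio $\lambda$. The {\em front projection} is
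$$
\Pi:\Heis^n\to\bbbr^{n+1},
\qquad
\Pi(x,y,z)=(x,z).
$$
It is locally Lipschitz, and $\Pi\circ\tau=\hat\tau\circ\Pi$, where $\hat\tau(x,z)=(\lambda x+\xi,\lambda^2z+\zeta)$.

The unrectifiability theorem below is due to Ambrosio and Kirchheim \cite{AK} and Magnani \cite{magnani}.
It is \cite[Theorem~3.2]{HM}.

\begin{lemma}
\label{unrect}
If $j>n$, $E\subset\bbbr^j$ is measurable, and $f:E\to\Heis^n$ is Lipschitz, then $\H^j(f(E))=0$.
\end{lemma}

The front projection improves this by one dimension.

\begin{lemma}
\label{front}
If $P$ is a polyhedron of dimension at most $n+2$ and $G:P\to\Heis^n$ is Lipschitz, then $\Pi(G(P))$ has
measure zero in $\bbbr^{n+1}$.
\end{lemma}
\begin{proof}
Along a horizontal curve of length at most $t$ that starts at $(x_0,y_0,z_0)$ we have
$$
|x-x_0|\leq t,
\qquad
|z-z_0-\langle y_0,x-x_0\rangle|=\Big|\int\langle y-y_0,dx\rangle\Big|\leq t^2.
$$
Hence the front projection of a ball of radius $t$ has volume at most $Ct^{n+2}$.
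By Lemma~\ref{unrect} with $j=n+2$ we have $\H^{n+2}(G(P))=0$, and the claim follows.
\end{proof}

Write $S^n=\{(u,t)\in\bbbr^n\times\bbbr:\,|u|^2+t^2=1\}$ and define
$$
\iota:S^n\to\Heis^n,
\qquad
\iota(u,t)=(u,-3tu,t^3).
$$
Since $t\,dt=-\langle u,du\rangle$, this smooth mapping is horizontal, and hence Lipschitz. Its front $\Pi\circ\iota$ is a
homeomorphism onto the surface $z=\pm(1-|x|^2)^{3/2}$, which lies in the box
$$
Q=[-2,2]^{n+1}.
$$
We will identify $S^n$ with polyhedral spheres by bi-Lipschitz homeomorphisms when convenient.

Let $I=\{\xi\}\times[z^-,z^+]$ be a vertical segment in $\bbbr^{n+1}$. For $\eps>0$ put
$\omega(z)=\eps\min\{z-z^-,z^+-z\}$ and
$$
\psi_{I,\eps}(x,z)=\frac{x-\xi}{\omega(z)-|x-\xi|}
\quad\mbox{if $|x-\xi|<\omega(z)$},
\qquad
\psi_{I,\eps}(x,z)=\infty
\quad\mbox{otherwise.}
$$
This is a continuous mapping of $\bbbr^{n+1}\setminus\partial I$ into $\bbbr^n\cup\{\infty\}=S^n$.
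On a compact set disjoint from $I$ it equals $\infty$ for all small $\eps$.

We call $I$ {\em standard} if $|\xi|<1/2$, $|z^-|<1/2$ and $1<z^+<2$. A standard segment lies in the interior of $Q$
and crosses the front of $\iota$ exactly once, transversally. Therefore
\begin{equation}
\label{degree}
\psi_{I,\eps}\circ\Pi\circ\iota:S^n\to S^n
\quad
\mbox{has degree $\pm1$ if $I$ is standard.}
\end{equation}

For $q=n$ and $q=n+1$ the group $\pi_q(S^n)$ is cyclic and its quotient by $2\pi_q(S^n)$ is $\bbbz_2$.
We write $[f]\in\bbbz_2$ for the class of $f:S^q\to S^n$ in that quotient. The same notation is used for a mapping of a
$q$-cell that is constant on the boundary.

\begin{lemma}
\label{cocycle}
Let $q\in\{n,n+1\}$, let $\T$ be a finite simplicial complex, and let $\Psi:\T^{q+1}\to S^n$ be continuous and constant on
$\T^{q-1}$. Then $v(\sigma)=[\Psi|_\sigma]$ defines a $q$-cocycle with values in $\bbbz_2$, and
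$\langle v,s\rangle=[\Psi\circ s]$ for every $s:S^q\to\T^q$.
\end{lemma}
\begin{proof}
The space $\T^q/\T^{q-1}$ is a wedge of $q$-spheres with $q\geq 2$, so its $q$th homotopy and homology groups coincide.
This gives the formula. Applied to the boundary of a $(q+1)$-simplex, over which $\Psi$ extends, it shows that $v$ is a cocycle.
\end{proof}

Let us explain what has to be done with these tools. If $G$ is a Lipschitz mapping of a ball of dimension at most $n+2$, then
by Lemma~\ref{front} the mapping $\psi_{I,\eps}\circ\Pi\circ G$ is defined on the whole ball for almost every $I$.
This recovers the known results for $k=n$ and $k=n+1$. In higher dimensions it fails: the fillings of Wenger and Young cover
the region bounded by the front of $\iota$. We will therefore keep only the cocycle of Lemma~\ref{cocycle}.
For $q=n$ this causes no trouble, because a generic vertical segment misses the front of an $(n-1)$-skeleton.
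For $q=n+1$ the segment has to miss the front of an $n$-skeleton, and that is not a generic condition.
The difficulty is real. If $n\geq 4$, $\eta$ generates $\pi_{n+1}(S^n)$, and $\iota_1$, $\iota_2$ are two distant copies of $\iota$, then the natural
candidate in dimension $2n+1$, namely the Whitehead product $[\iota_1\eta,\iota_2\eta]=\pm[\iota_1\eta^2,\iota_2]$, has a Lipschitz filling by \cite{WY2}.
We overcome this by replacing one copy of $\iota$ with so many small copies that no Lipschitz $n$-dimensional set
can reach all of them.

Every polyhedron is piecewise linearly homeomorphic to a union of faces of a unit cube. We fix such a cubical structure
on each model $A$.

\begin{proposition}
\label{realization}
For every model $(A,\kappa)$ of degree $q$ there is a Lipschitz mapping $b:\Sigma A\to\Heis^n$ with the following property.
Let $P$ be a polyhedron of dimension at most $q-1$, let $f:P\to\bbbr^{n+1}$ be Lipschitz, and let $E\subset\bbbr^{n+1}$
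have measure zero. Then there is a vertical segment $I$ in the interior of $Q$ such that
\begin{enumerate}
\item $I\cap f(P)=\emptyset$;
\item the endpoints of $I$ belong neither to $E$ nor to $\Pi(b(\Sigma A^{q-1}))$;
\item for all small $\eps$ and all $s:S^q\to\Sigma A^{q-1}$ we have
$[\psi_{I,\eps}\circ\Pi\circ b\circ s]=\langle\kappa,s\rangle$.
\end{enumerate}
\end{proposition}

We postpone the proof to the next section and first derive Theorem~\ref{extension}.

\begin{proof}[Proof of Theorem~\ref{extension}]
Let $b_i:\Sigma A_i\to\Heis^n$ be the mapping from Proposition~\ref{realization}, followed by the isometry
$(x,y,z)\mapsto(x+iR\e_2,y,z)$. Let $\Omega_i=[-2,2]^n+iR\e_2$. For large $R$ the cubes $\Omega_i$ are pairwise disjoint,
they miss the line $\bbbr\e_1$, and
$$
\x(b_j(\Sigma A_j))\cap\Omega_i=\emptyset
\quad\mbox{for $j\neq i$.}
$$
Let $\Omega=\bigcup_i\Omega_i$. Extend the $b_i$ to $b:Y\to\Heis^n$ by mapping the $r$ segments to Lipschitz curves that start at $0$.

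Let $Z$, $Z'$ and $G$ be as in the theorem. Choose a triangulation $\T$ of $Z$ in which $Z'$, $Y$, $\Sigma A_i$ and
$\Sigma A_i^{q_i-1}$ are subcomplexes. Take it so fine that the image of a simplex under $\x\circ G$ meets at most one of the cubes $\Omega_i$.
Let $\T_i$ be the subcomplex formed by the simplices whose images miss $\Omega_i$.
It contains $Z'$ and all $\Sigma A_j$ with $j\neq i$.

Put $F=\Pi\circ G$. By Lemma~\ref{front} the set $E=F(\T^{n+2})$ has measure zero.
Apply Proposition~\ref{realization}, translated by $iR\e_2$, with this set $E$ and with $f=F|_{\T^{q_i-1}}$.
We obtain a segment $I_i$ in the interior of $\Omega_i\times[-2,2]$. Since $q_i+1\leq n+2$, the mapping
$$
\Psi_i=\psi_{I_i,\eps}\circ F
$$
is defined and continuous on $\T^{q_i+1}$. For small $\eps$ it equals $\infty$ on $\T^{q_i-1}$ and on $\T_i^{q_i+1}$.
Lemma~\ref{cocycle} gives a $q_i$-cocycle $v_i$ on $\T$ that vanishes on $\T_i$. Hence there is a mapping
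$\Theta_i:Z\to K_i$ that represents $v_i$ and sends $\T_i\cup\T^{q_i-1}$ to the base point.

Each simplex belongs to all but at most one of the complexes $\T_i$. Therefore
$$
\Theta=(\Theta_1,\ldots,\Theta_r):Z\to K_1\times\ldots\times K_r
$$
takes values in the wedge $\K$. It sends $Z'$ and the $r$ segments of $Y$ to the base point, and it maps $\Sigma A_i$ into $K_i$.
The space $\Sigma A_i^{q_i-1}$ is $(q_i-1)$-connected and its homology in dimension $q_i$ is mapped onto that of $\Sigma A_i$.
Thus a class in $H^{q_i}(\Sigma A_i;\bbbz_2)$ is determined by its values on the spheres $s:S^{q_i}\to\Sigma A_i^{q_i-1}$.
For these spheres
$$
\langle v_i,s\rangle=[\Psi_i\circ s]=\langle\kappa_i,s\rangle
$$
by Lemma~\ref{cocycle} and condition (3). Hence $\Theta_i$ represents $\kappa_i$ on $\Sigma A_i$, and $\Theta|_Y$ is homotopic to $\chi$.
\end{proof}

\section{Self-similar mappings}
\label{selfsimilar}

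In this section we prove Proposition~\ref{realization}. Let $A$ be a connected cubical complex and $B\subset A$ a subcomplex.
A {\em family of paths over $B$} is a Lipschitz mapping $u:B\times[0,1]\to\Heis^n$ that is constant on $B\times\{0\}$
and on $B\times\{1\}$. A single Lipschitz path is regarded as a family that does not depend on the point of $B$.
Homotopies of families are Lipschitz and keep both endpoints fixed. Families with matching endpoints can be concatenated
in the second variable, with equal time given to each. A family over $A$ defines a Lipschitz mapping of $\Sigma A$
that is constant on each of the two cones.

The next lemma will be used twice. Its hypothesis $N\leq(8\lambda)^{-p}$ says that a cell of dimension at least $p$ has room for
$N$ disjoint cubes of side $2\lambda$.

\begin{lemma}
\label{iteration}
Let $p\geq 3$, $\lambda>0$ and $1\leq N\leq(8\lambda)^{-p}$. Suppose that for every $\alpha$ in a set $\F$ we are given
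\begin{itemize}
\item a number $\Vert\alpha\Vert\geq 0$ and elements $\alpha_1,\ldots,\alpha_N\in\F$ with
$\Vert\alpha_i\Vert\leq\lambda\Vert\alpha\Vert$;
\item a family $u_\alpha$ over $A^{p-2}$ and families $\gamma_{\alpha,0},\ldots,\gamma_{\alpha,N}$ over $A$;
\item a homotopy $H_\alpha$ over $A^{p-2}$ from $u_\alpha$ to the concatenation
\begin{equation}
\label{word}
V_\alpha=\gamma_{\alpha,0}*u_{\alpha_1}*\gamma_{\alpha,1}*\ldots*u_{\alpha_N}*\gamma_{\alpha,N}.
\end{equation}
\end{itemize}
Assume that these mappings are $C\Vert\alpha\Vert$-Lipschitz, with $C$ independent of $\alpha$.
Then the $u_\alpha$ extend to $C'\Vert\alpha\Vert$-Lipschitz families over $A$, with $C'$ independent of $\alpha$.

Moreover, if $\sigma$ is a cube of $A$ of dimension $p-1$, then $\sigma\times[0,1]$ is the union of a collar that $u_\alpha$ maps into
the image of $H_\alpha$, and of a ball on which $u_\alpha$ is a reparametrization of $V_\alpha|_{\sigma\times[0,1]}$.
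\end{lemma}
\begin{proof}
We extend $u_\alpha$ and $H_\alpha$, for all $\alpha$ at once, over one cube of $A$ at a time, in the order of increasing dimension.
Let $\dim\sigma\geq p-1$ and suppose that the extensions are already defined over $\partial\sigma$.
The cell $c=\sigma\times[0,1]$ is a unit cube of dimension at least $p$. Place its center at the origin.
The homotopy $H_\alpha$ is known on $\partial c\times[0,1]$, since it is constant on $\sigma\times\{0\}$ and on $\sigma\times\{1\}$.

Assume for a moment that the $u_{\alpha_i}$ are known on $c$, so that $V_\alpha$ is defined on $c$. For $0\leq t\leq 1$ define $W_t$ on $c$ by
\begin{align*}
W_t\Big(\frac{1+t}{2}\,a\Big)&=V_\alpha(a) &&\mbox{for $a\in c$},\\
W_t(sa)&=H_\alpha\big(a,\,t+2(1-s)\big) &&\mbox{for $a\in\partial c$ and $\frac{1+t}{2}\leq s\leq 1$.}
\end{align*}
The mappings $u_{\alpha_i}|_c$ enter $W_0$ only on $N$ disjoint boxes $c_1',\ldots,c_N'$ in the interior of $c$, and these boxes do not depend on $\alpha$.

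Choose disjoint cubes $c_1,\ldots,c_N$ of side $2\lambda$ in the interior of $c$, with edges parallel to those of $c$.
There is a smooth isotopy $\Xi_t$ of $c$, fixed near $\partial c$, such that $\Xi_0={\rm id}$ and $\Xi_1$ maps $c_i$ onto $c_i'$
by an affine mapping with a positive diagonal matrix. Indeed, we can shrink the cubes, move them along disjoint arcs, expand them,
and extend this motion to an ambient isotopy. We want to solve the equations
\begin{equation}
\label{recursion}
u_\alpha=W_0\circ\Xi_1
\quad\mbox{on $c$,}\qquad \alpha\in\F.
\end{equation}

Outside the interiors of the $c_i$ the right hand side involves only known mappings. There it is
$C_1\Vert\alpha\Vert$-Lipschitz, and it has the prescribed values on $\partial c$.
On $c_i$ equation \eqref{recursion} says that $u_\alpha$ is a copy of $u_{\alpha_i}|_c$ whose domain has been scaled by $2\lambda$.
Iterating $l$ times we define $u_\alpha$ outside the interiors of $N^l$ disjoint cubes of side $(2\lambda)^l$.
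The pieces agree on common boundaries. Each piece is $C_1\Vert\alpha\Vert$-Lipschitz, because
$\Vert\alpha_i\Vert/(2\lambda)\leq\Vert\alpha\Vert$.

If a segment crosses one of the removed cubes, then the part inside the cube can be replaced by a curve on its boundary, of comparable length.
Hence the mapping obtained after $l$ steps is $C_2\Vert\alpha\Vert$-Lipschitz, with $C_2$ independent of $l$ and $\alpha$.
In the limit $u_\alpha$ is defined on a dense subset of $c$. Since $\Heis^n$ is complete, it extends to a Lipschitz solution of \eqref{recursion}.

Finally put $H_\alpha(\cdot,t)=W_t\circ\Xi_{1-t}$ on $c$. This is a $C_3\Vert\alpha\Vert$-Lipschitz homotopy from $u_\alpha$ to $V_\alpha$
which agrees with the given one on $\partial c$. The complex $A$ has finitely many cubes, so the constants remain bounded.
The last assertion of the lemma is read from \eqref{recursion}.
\end{proof}

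We will need the following extension theorem, \cite[3.5.D]{gromov}, \cite{WY1}.

\begin{lemma}
\label{connected}
There is $C=C(n)$ such that for $1\leq j\leq n$ every $L$-Lipschitz mapping $\partial[0,1]^j\to\Heis^n$ has a $CL$-Lipschitz extension to $[0,1]^j$.
\end{lemma}

Let $(A,\kappa)$ be a model of kind (B) or (C). Represent $\kappa$ by a cellular $n$-cocycle. Fix a base point $*\in S^n$ and put $o=\iota(*)$.
Choose a Lipschitz mapping $\theta:A^n\times[0,1]\to S^n$ that equals $*$ on $A^n\times\{0,1\}$ and on $A^{n-1}\times[0,1]$, and satisfies
$$
[\theta|_{\sigma\times[0,1]}]=\kappa(\sigma)
\quad\mbox{for every $n$-cube $\sigma$ of $A$.}
$$

\begin{lemma}
\label{atom}
The family $\iota\circ\theta$ extends to a family of paths $a$ over $A$.
\end{lemma}
\begin{proof}
For the kind (B) there is nothing to prove, because $A=A^n$. Let $n\geq 4$. Since $\pi_{n+1}(S^n)=\bbbz_2$ and $\kappa$ is a cocycle,
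$\theta$ extends to a Lipschitz mapping $A^{n+1}\times[0,1]\to S^n$ that equals $*$ on both ends. We will apply Lemma~\ref{iteration} with $p=n+3$.
The set $\F$ consists of all Lipschitz mappings $\alpha:S^n\to\Heis^n$, where $S^n=\partial[0,1]^{n+1}$, and
$$
\Vert\alpha\Vert=\lip\alpha,
\qquad
u_\alpha=\alpha\circ\theta.
$$

The mappings $\alpha_i$ are defined as in \cite{WY2}. For a large integer $m$ divide the $(n+1)$-dimensional disc
$$
\Delta=\big(S^n\times[0,m]\big)\cup\big([0,1]^{n+1}\times\{0\}\big)
$$
into $N\leq(2n+3)m^{n+2}$ cubes of side $1/m$. Let $J$ be the $n$-skeleton of this division. Let $j:S^n\to J$ be the identification with
$\partial\Delta=S^n\times\{m\}$. Let $j_1,\ldots,j_N:S^n\to J$ be similarities onto the boundaries of the cubes, oriented so that $j$ is homologous to
$j_1+\ldots+j_N$.

Given $\alpha$, we may assume after a left translation that $\alpha(*)=0$. Define $\bar\alpha=\alpha$ on $\partial\Delta$. At the vertices put
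$\bar\alpha(v,t)=\delta_{t/m}(\alpha(v))$ if $t>0$ and $\bar\alpha(v,0)=0$. On compact sets $d_{cc}$ is bounded by a multiple of the square root of the Euclidean distance.
By scaling,
$$
d_{cc}(\delta_s\mathbf p,\delta_t\mathbf p)\leq C|s-t|^{1/2}d_{cc}(\mathbf p,0)
\quad\mbox{for $\mathbf p\in\Heis^n$ and $s,t\in[0,1]$.}
$$
Hence adjacent vertices have images at distance at most $C(n)\Vert\alpha\Vert/m$. Applying Lemma~\ref{connected} skeleton by skeleton, we extend
$\bar\alpha$ to $J$ so that it is $C(n)\Vert\alpha\Vert$-Lipschitz on each cell. The mappings $\alpha_i=\bar\alpha\circ j_i$ then satisfy
$\Vert\alpha_i\Vert\leq\lambda\Vert\alpha\Vert$ with $\lambda=C(n)/m$. We fix $m$ so large that
$$
N\leq(2n+3)m^{n+2}\leq(8\lambda)^{-(n+3)}.
$$

Choose Lipschitz paths $\gamma_0,\ldots,\gamma_N$ in $J$ which join $j(*),j_1(*),\ldots,j_N(*),j(*)$ in this order. We claim that
\begin{equation}
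\label{additive}
j\theta
\quad\mbox{and}\quad
\gamma_0*j_1\theta*\gamma_1*\ldots*j_N\theta*\gamma_N
\end{equation}
are homotopic in $J$ with fixed endpoints. The complex $J$ is homotopy equivalent to the wedge of the $N$ spheres $j_i$, and $j$ has degree one on each of them.
Thus every projection of either mapping in \eqref{additive} to a sphere of the wedge is homotopic to $\theta$.
The inclusion of the wedge in the product of the spheres is $(2n-1)$-connected, and $A^{n+1}\times[0,1]$ has dimension at most $n+2\leq 2n-2$.
This proves the claim.

Fix a Lipschitz homotopy $H$ between the mappings \eqref{additive}. The data $\gamma_{\alpha,i}=\bar\alpha\circ\gamma_i$ and
$H_\alpha=\bar\alpha\circ H$ satisfy the assumptions of Lemma~\ref{iteration}, and we take $a=u_\iota$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{realization}]
For the kind (A) we have $\Sigma A=S^n$ and we take $b=\iota$. Since $\dim P\leq n-1$, almost every vertical line misses $f(P)$.
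By the Fubini theorem there is a standard segment that satisfies (1) and (2). Condition (3) follows from \eqref{degree}.

Now let the model be of kind (B) or (C), so that $q=n+1$. A similarity \eqref{similarity} reduces the volume of $Q$ by the factor $\lambda^{n+2}$.
Hence for small $\lambda$ we can choose an integer $N$ with
\begin{equation}
\label{count}
\lambda^{-n}<N\leq(8\lambda)^{-(n+1)}
\end{equation}
and similarities $\tau_0,\ldots,\tau_N$ of the form \eqref{similarity}, with ratio $\lambda$, such that the boxes $\hat\tau_i(Q)$ are pairwise disjoint
and contained in $Q$. The second inequality in \eqref{count} will allow us to construct $b$, and the first one will give us the segment.

For a word $w=i_1\ldots i_l$ in the letters $1,\ldots,N$ put $\tau_w=\tau_{i_1}\circ\ldots\circ\tau_{i_l}$ and $|w|=l$. The empty word is allowed. The boxes
$$
Q_w=\hat\tau_w(\hat\tau_0(Q))
$$
are pairwise disjoint. They are also disjoint from the Cantor set $\Lambda=\bigcap_l\bigcup_{|w|=l}\hat\tau_w(Q)$.

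Let $\beta_i$ be a Lipschitz path from $o$ to $\tau_i(o)$, let $\bar\beta_i$ be the reversed path, and let $\Gamma$ be the union of the images of $\beta_0,\ldots,\beta_N$.
With $a$ from Lemma~\ref{atom} define
$$
\gamma_0=\beta_0*\tau_0a*\bar\beta_0*\beta_1,
\qquad
\gamma_i=\bar\beta_i*\beta_{i+1}\quad (0<i<N),
\qquad
\gamma_N=\bar\beta_N.
$$
We apply Lemma~\ref{iteration} with $p=n+1$. The set $\F$ consists of all words, $\Vert w\Vert=\lambda^{|w|}$, and the successors of $w$ are the words $wi$.
Over $A^{n-1}$ let $u_w$ be the constant path at $\tau_w(o)$, and let $\gamma_{w,i}=\tau_w\circ\gamma_i$. Since $a=o$ over $A^{n-1}$, the concatenation
\eqref{word} is there a single loop that runs back and forth along the paths $\tau_w\beta_i$. Let $H_w$ contract it along these paths.
The lemma extends $u_w$ over $A$. We let $b:\Sigma A\to\Heis^n$ be the mapping defined by $u_w$ for the empty word.

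Let $\sigma$ be an $n$-cube of $A$ and $c=\sigma\times[0,1]$. We use the last assertion of Lemma~\ref{iteration} repeatedly. It shows that for every word $w$ the cell $c$ contains
a ball $c_w$ on which $b$ is a reparametrization of
$$
\tau_w\circ\tau_0\circ\iota\circ\theta|_c .
$$
In particular $\Pi(b(c_w))\subset Q_w$. Any point of $c$ outside the interiors of these balls is either mapped into
$\Gamma_\infty=\bigcup_w\tau_w(\Gamma)$, or it lies in a nested sequence of cells on which $b$ is a copy of $u_w$, with $|w|\to\infty$.
In the second case its image is the limit of the points $\tau_w(o)$, so its front projection belongs to $\Lambda$.

Let $P$, $f$ and $E$ be given. By Lemma~\ref{front} we may enlarge $E$ so that it contains $\Pi(b(\Sigma A^n))$.
Let $f_1:P\to\bbbr^n$ be the $x$-component of $f$. Since $\dim P\leq n$ and $f_1$ is Lipschitz, the area formula gives
$$
M:=\int_{\bbbr^n}\#f_1^{-1}(\xi)\,d\xi<\infty.
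$$
The segments $\hat\tau_w\hat\tau_0(I)$, with $I$ standard, lie over the points of a ball $B_w\subset\bbbr^n$ of radius $\lambda^{|w|+1}/2$.
Let $E_w$ be the set of those $\xi\in B_w$ for which the vertical line over $\xi$ meets $f(P)\cap Q_w$.
The boxes $Q_w$ are disjoint, so for every $l$
$$
\sum_{|w|=l}\H^n(E_w)\leq M,
\qquad\mbox{while}\qquad
\sum_{|w|=l}\H^n(B_w)=C(N\lambda^n)^l.
$$
By \eqref{count} the second sum tends to infinity with $l$. Hence there is a word $w$ for which $B_w\setminus E_w$ has positive measure.

The set $\x(\Gamma_\infty)$ is a countable union of Lipschitz curves, so it has measure zero in $\bbbr^n$.
By the Fubini theorem there is a standard segment whose image $I$ under $\hat\tau_w\hat\tau_0$ lies over a point of
$B_w\setminus(E_w\cup\x(\Gamma_\infty))$ and has both endpoints outside $E$. This segment lies in the interior of $Q_w\subset Q$ and satisfies (1) and (2).

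It remains to check (3). The segment $I$ misses $\Pi(\Gamma_\infty)$, the set $\Lambda$, and all boxes $Q_{w'}$ with $w'\neq w$.
Thus for every cell $c=\sigma\times[0,1]$ as above it misses the compact set $\Pi(b(c\setminus{\rm int}\,c_w))$.
For small $\eps$ the mapping $\Psi=\psi_{I,\eps}\circ\Pi\circ b$ is therefore equal to $\infty$ on all of $\Sigma A^n$ except for the balls $c_w$, one in each cell $c$.
On $c_w$ it is a reparametrization of $\theta|_c$ followed by a mapping of degree $\pm1$, by \eqref{degree}. Hence $[\Psi|_c]=\kappa(\sigma)$.
As in Lemma~\ref{cocycle}, it follows that $[\Psi\circ s]=\langle\kappa,s\rangle$ for all $s:S^{n+1}\to\Sigma A^n$.
\end{proof}

This completes the proofs of Theorems~\ref{extension} and~\ref{main}.

\section{Applications}
\label{ap}

Equip $\Heis^n$ with the left invariant Riemannian metric in which the vector fields
$\partial_{x_i}+y_i\partial_z$, $\partial_{y_i}$ and $\partial_z$ are orthonormal, and let $d_R$ be the associated distance.
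This is a contractible Riemannian manifold, so every Lipschitz sphere in it has a Lipschitz extension to the ball.
Theorem~\ref{main} shows that the Lipschitz constant of the extension cannot be controlled linearly.

\begin{theorem}
Let $n\geq 2$ and $k\geq 2n-1$. There is no constant $C$ such that every $L$-Lipschitz mapping $S^k\to(\Heis^n,d_R)$, with $L>0$ arbitrary,
has a $CL$-Lipschitz extension to the unit ball of $\bbbr^{k+1}$.
\end{theorem}
\begin{proof}
Suppose that such a constant exists. For $t\geq 1$ the distance
$$
d_t(\mathbf p,\mathbf q)=t^{-1}d_R(\delta_t\mathbf p,\delta_t\mathbf q)
$$
has the same extension property, with the same constant.
It is the Riemannian distance for which $\partial_z$ has length $t$, and it is well known that $d_t$ increases to $d_{cc}$ as $t\to\infty$, \cite{gromov}.

Let $g:S^k\to(\Heis^n,d_{cc})$ be $L$-Lipschitz. For every $t$ it has an extension $G_t$ which is $CL$-Lipschitz with respect to $d_t$, and hence
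with respect to $d_s$ for all $1\leq s\leq t$. By the Arzel\`a-Ascoli theorem for the distance $d_1$, there is a sequence $t_i\to\infty$ such that $G_{t_i}$ converges uniformly
to an extension $G$ of $g$. The limit is $CL$-Lipschitz with respect to every $d_s$, and so with respect to $d_{cc}$.
Thus $\pil_k(\Heis^n)=0$, which contradicts Theorem~\ref{main}.
\end{proof}

\end{document}
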